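\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\interior}{int}
\newcommand{\R}{\mathbb R}

\title{Boundary $C^{2,\gamma}$ regularity for optimal transport potentials without the MTW condition: the threshold $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much continuity forces an optimal transport map to be a diffeomorphism when the cost satisfies no curvature condition. The cost is smooth, bi-twisted and nondegenerate, the densities are positive and $C^{0,\alpha}$, and the domains are mutually $c$-convex and $C^{1,\beta}$. We show that the potentials are $C^{2,\gamma}$ up to the boundary, $\gamma=\min\{\alpha,\beta\}$, if and only if the optimal map and its inverse have modulus of continuity $o(r^{1/3})$. The exponent does not depend on the dimension, and $O(r^{1/3})$ is not enough. The same modulus for the gradients of the potentials implies smoothness on every closed Riemannian manifold. In the interior, a H\"older exponent above $(n-1)/(n+1)$ for the map alone suffices, and this is also sharp. The proof uses a monotonicity formula in which the Ma--Trudinger--Wang tensor appears as a single quartic term.
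\end{abstract}

\section{Introduction}

This paper concerns the regularity of optimal transport for costs that need not satisfy the Ma--Trudinger--Wang (MTW) condition. For such costs the optimal map can be discontinuous even when all the data are smooth. We show that there is nevertheless a gap. Either the map is as regular as the data allow, up to the boundary, or one of the map and its inverse is no better than $C^{1/3}$.

Let $n\ge2$, $0<\alpha,\beta<1$ and $\gamma=\min\{\alpha,\beta\}$. The source $\Omega$ and the target $\Lambda$ are bounded open subsets of $\R^n$ with negligible boundaries. The cost $c$ is smooth, bi-twisted and nondegenerate near $\overline\Omega\times\overline\Lambda$. The densities $\rho\in C^{0,\alpha}(\overline\Omega)$ and $\bar\rho\in C^{0,\alpha}(\overline\Lambda)$ are positive and have the same mass. We write $T$ for the optimal map, $u,v$ for the potentials, and $[T]_{\theta;V}$ for the H\"older seminorm of exponent $\theta$ on $V$.

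\begin{theorem}\label{main}
Let $\Omega,\Lambda$ be mutually $c$-convex with $C^{1,\beta}$ boundaries. There is $\epsilon_0>0$, depending only on the cost, the domains, $\alpha$, and a bound for the $C^{0,\alpha}$ norms of $\log\rho$ and $\log\bar\rho$, with the following property. Let $T$ be a homeomorphism from a neighborhood $V$ of $x_0$ in $\overline\Omega$ onto a neighborhood $V^*$ of $y_0=T(x_0)$ in $\overline\Lambda$. Assume one of the following:
\begin{enumerate}
\item[(a)] $[T]_{1/3;V}\,[T^{-1}]_{1/3;V^*}\le\epsilon_0$;
\item[(b)] $T\in C^{0,\theta}(V)$ and $T^{-1}\in C^{0,\theta^*}(V^*)$, with $\frac{\theta}{1+\theta}+\frac{\theta^*}{1+\theta^*}>\frac12$;
\item[(c)] the strong MTW condition A3s holds at the single pair $(x_0,y_0)$.
\end{enumerate}
Then $u$ and $v$ are $C^{2,\gamma}$ up to the boundary near $x_0$ and $y_0$. If $V,V^*$ are open in $\R^n$, no assumption on the shape of the domains is needed, and one may take $\gamma=\alpha$.
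\end{theorem}

If both potentials are $C^2$ up to the boundary, then $T$ is bi-Lipschitz. Case (a) therefore characterizes regularity for an arbitrary cost.

\begin{corollary}
For domains as in Theorem \ref{main}, we have $u\in C^{2,\gamma}(\overline\Omega)$ and $v\in C^{2,\gamma}(\overline\Lambda)$ if and only if $T:\overline\Omega\to\overline\Lambda$ is a homeomorphism and both $T$ and $T^{-1}$ have modulus of continuity $o(r^{1/3})$.
\end{corollary}

Case (c) contains the boundary regularity proved by Hong and Wang \cite{HW}. They assume A3s on the whole product, and $T$ is then a homeomorphism by \cite[Theorem 5.1]{HW}. In the interior one can also dispense with the inverse map.

\begin{theorem}\label{one}
If $T$ is $C^{0,\theta}$ near $x_0\in\Omega$ for some $\theta>\frac{n-1}{n+1}$, then $T$ is a $C^{1,\alpha}$ diffeomorphism near $x_0$.
\end{theorem}

The exponent $1/3$ also keeps the map away from the cut locus.

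\begin{theorem}\label{manifold}
On a closed connected smooth Riemannian $n$-manifold, take $c=d^2/2$ and smooth positive densities. Suppose that $\nabla u$ and $\nabla v$ have modulus of continuity $o(r^{1/3})$, or that $u\in C^{1,\theta}$ with $\theta>\frac{n-1}{n+1}$. Then $T(x)$ never belongs to the cut locus of $x$, and $T$ is a smooth diffeomorphism.
\end{theorem}

\begin{theorem}\label{sharp}
(i) There are a smooth bi-twisted nondegenerate cost, mutually $c$-convex discs in $\R^2$ and smooth positive densities such that $T,T^{-1}\in C^{0,1/3}$, while $T$ has no larger H\"older exponent. The same interior singularity occurs in every dimension $n\ge2$.

(ii) For every $n\ge2$, Theorem \ref{one} fails at $\theta=\frac{n-1}{n+1}$, for a polynomial cost and constant densities.
\end{theorem}

The exponent arises as follows. In coordinates adapted to a transport pair, $-c=q\cdot p+O(|q|^2|p|^2)$. If $T^{\pm1}\in C^{0,\theta}$, we show that sections of height $h$ have radius $O(h^{\theta/(1+\theta)})$. The quartic term is then negligible compared with $h$ when $\theta>1/3$. At the boundary this bound does not follow from duality alone, and we obtain it from conservation of mass. We then prove a monotonicity formula whose only curvature term is that quartic. It gives homogeneous blow-ups at most scales, hence $C^{1,1-\varepsilon}$ estimates and obliqueness. A perturbation argument completes the proof.

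These results are regularity criteria. We do not estimate the size of the set where they fail, and we do not treat the weak MTW condition by itself. We also do not prove sharpness within the class of squared Riemannian distances.

\medskip\noindent\textbf{Use of AI.} The proofs and the text of this paper were produced by an AI system.

\section{The optimal transport problem}

Put $b=-c$. The cost is \emph{bi-twisted} if $D_xb(x,\cdot)$ and $D_yb(\cdot,y)$ are injective, and \emph{nondegenerate} if $\det b_{xy}\neq0$. The domains are \emph{mutually $c$-convex} if $D_yb(\Omega,y)$ and $D_xb(x,\Lambda)$ are convex for all $y\in\overline\Lambda$ and $x\in\overline\Omega$. The optimal map exists, is unique, and is injective off a null set. The potentials satisfy $u(x)+v(y)\ge b(x,y)$, with equality on its graph. Each is a supremum of uniformly smooth functions and is therefore semiconvex on a neighborhood of its domain.

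For $b=x\cdot y$, boundary regularity on convex domains was developed by Caffarelli \cite{Ca}, Chen, Liu and Wang \cite{CLW}, and Collins and Tong \cite{CT}, among others. The last paper introduced a monotonicity formula, related to one of Yuan \cite{Yu}. For general costs, Ma, Trudinger and Wang \cite{MTW} found a sufficient condition for regularity. Loeper \cite{Lo} showed that its weak form is necessary for continuity with arbitrary smooth data. Under the weak condition, global estimates on uniformly $c$-convex domains are due to Trudinger and Wang \cite{TW}, with a recent Sobolev and H\"older theory by Li, Wang and Wang described in \cite{JLLS}. Hong and Wang \cite{HW} carried the method of \cite{CT} over to A3s costs through the Kim--McCann metric.

Without the MTW condition, De Philippis and Figalli \cite{DF} proved regularity off a closed null set. There are also $\epsilon$-regularity theorems, in the interior \cite{DF,OPR} and at the boundary \cite{CF}, for solutions already close to a smooth one. The closest precedent for our results is a theorem of Urbas \cite{Ur}: generalized solutions of the standard Monge--Amp\`ere equation of class $C^{1,\theta}$, $\theta>1-2/n$, are regular. The volume argument for Theorem \ref{one} is in the spirit of that theorem. The examples of Theorem \ref{sharp} are relatives of the Heinz--Lewy example \cite{Sc}.

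We use the coordinates of \cite{FKM}. The passage from monotonicity to homogeneity, section estimates and obliqueness follows the plan of \cite{CT}. From \cite{HW} we take the exponential convexification, the count of bad heights, and the choice of test point for obliqueness. Comparison with an even solution of $\det D^2w=1$ goes back to \cite{CF,CLW}.

\section{Optimal transport potentials and normalization}

Through Section \ref{final} we work under the hypotheses of Theorem \ref{main}. A \emph{base pair} is a pair $(x_1,y_1)=(x_1,Tx_1)$ with $x_1$ in a small neighborhood of $x_0$, which we shrink finitely many times. All estimates are uniform in the base pair. Each has a dual version with source and target interchanged, marked by a star.

From now on $c,C$ denote constants depending only on the quantities listed for $\epsilon_0$. In case (c) they may also depend on the A3s constant and the moduli of continuity of $T^{\pm1}$. Constants written $C_T$, and the thresholds implicit in ``small $h$'' and ``near the origin'', may depend on $T$.

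\subsection{Normalization at a base pair}

Subtract functions of one variable from $u,v,b$, preserving $u+v-b$, so that $b(\cdot,y_1)=b(x_1,\cdot)=0$ and $u(x_1)=v(y_1)=0$. Use the coordinates
\[
q=D_yb(x,y_1),\qquad p=b_{xy}(x_1,y_1)^{-1}D_xb(x_1,y).
\]
The domains become convex sets $Q,P$ with uniformly bounded diameters and inradii bounded below. In the interior case we take $Q,P$ to be small balls. Multiplying $p,u,v,b$ by one positive constant, we arrange that the transformed densities agree at the origin.

Now $D_pb(q,0)=q$ and $D_qb(0,p)=p$. Taylor's formula gives
\begin{equation}\label{taylor}
b=q\cdot p+r,\qquad |D_q^iD_p^jr|\le C|q|^{2-i}|p|^{2-j}\quad(0\le i,j\le2).
\end{equation}
Put $r_4(q,p)=\frac14b_{ij\bar k\bar l}(0,0)q^iq^jp^kp^l$. Then $r-r_4$ satisfies the same bounds with an extra factor $|q|+|p|$.

The third derivatives of $b$ vanish at the origin, so $r_4$ is a positive multiple of the MTW tensor at the base pair. Condition A3s says that $r_4(\xi,\zeta)>0$ for nonzero orthogonal $\xi,\zeta$. In case (c), compactness therefore gives
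\begin{equation}\label{a3s}
r_4(\xi,\zeta)\ge c|\xi|^2|\zeta|^2-C(\xi\cdot\zeta)^2\qquad\text{for all }\xi,\zeta.
\end{equation}

Let $\Gamma$ be the graph $p=Tq$ near the origin. We have $u,v\ge0$, and on $\Gamma$
\[
u+v=b\le2|q||p|.
\]
Since $T$ is continuous, $u$ is $C^1$ up to the boundary and $Du=b_q=p+O(|q||p|^2)$. We regard functions on $\Gamma$ as functions of $q$, and set
\[
\tau=q\cdot Du(q),\qquad \tau^*=p\cdot Dv(p).
\]

\subsection{The equation}

By semiconvexity and the inequality $u+v\ge b$,
\[
D^2u=(H+b_{qq})\,dq+D^2_su,\qquad H\ge0,\quad D_s^2u\ge0,
\]
where $D_s^2u$ is the singular part. The maps $T^{\pm1}$ preserve null sets and are differentiable almost everywhere, with $DT=b_{qp}^{-1}H$. The chain rule and conservation of mass give, almost everywhere,
\begin{equation}\label{ma}
H^*=b_{qp}^\top H^{-1}b_{qp},\qquad \det H=\Phi:=|\det b_{qp}|\frac{\rho(q)}{\bar\rho(p)}.
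\end{equation}

\begin{lemma}\label{visc}
Let $\varphi$ be smooth and put $G=D^2\varphi-b_{qq}$. If $\varphi$ touches $u$ from above at an interior point, then $G\ge0$ and $\det G\ge\Phi$ there. If it touches from below and $G>0$, then $\det G\le\Phi$.
\end{lemma}
\begin{proof}
In the first case Jensen's lemma \cite[Lemma A.3]{CIL} gives nearby points where \eqref{ma} holds and $0\le H\le G+o(1)I$.

In the second case let $q_0$ be the contact point, and let $\psi(p)$ be the maximum of $b(\cdot,p)-\varphi$ over a small ball about $q_0$. Near $Tq_0$ this function is smooth, and $D^2\psi-b_{pp}=b_{qp}^\top G^{-1}b_{qp}$ at $Tq_0$. Since $T^{-1}$ is continuous, $\psi$ touches $v$ from above. Apply the first case to $v$.
\end{proof}

\section{Step 1 for the monotonicity formula: geometry of the sections}

Let $A\ni0$ be a convex body with John ellipsoid $g+E$, where $E$ is centered at the origin. Then $A\subset2nE$, and $E\supset B_{\ell/n}$ if $A$ contains a ball of radius $\ell$. We call $A'=\frac1{32}(g+A)$ the \emph{core} of $A$. For $q\in A'$ we have $16q\in A$ and $q+\frac1{32}E\subset A$. The polar body of $E$ is denoted by $E^\circ$.

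\begin{lemma}\label{convex}
For every norm and every $s>0$,
\[
|A\cap\{\|q\|\le s\}|\le C_n\,s\,|A|\big/\max_{q\in A}\|q\|.
\]
\end{lemma}
\begin{proof}
Let $a\in A$ have maximal norm. The sets $ta+\frac12(A\cap\{\|q\|\le s\})$, $0\le t\le\frac12$, lie in $A$. At least $\|a\|/(4s)$ of them are pairwise disjoint.
\end{proof}

Sublevel sets of $u$ need not be convex, so we use their convex hulls. For a small $r_0$ chosen below, put
\[
S_h=\conv\{q\in\overline Q:\ |q|\le r_0,\ u(q)\le h\},\qquad L=L(h)=\max_{S_h}|q|.
\]
Let $E_h$ be the centered John ellipsoid of $S_h$, and define $S_h^*,L^*$ dually. Since $v=o(|p|)$, we have $h/L^*\to0$ as $h\to0$. Follow a segment from $0$ in $\overline Q\cap B_{h/(4L^*)}$. As long as $b\le h$, we have $p\in S_h^*$ and hence $b\le2|q|L^*\le h/2$. Thus, for small $h$,
\begin{equation}\label{inner}
\overline Q\cap B_{h/(4L^*)}\subset S_h,\qquad B_{ch/L^*}\subset E_h.
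\end{equation}
Suppose that $G\subset S_h$, $T(G)\subset S_h^*$ and $|G|\ge c(|S_h|+|S_h^*|)$. Lemma \ref{convex}, applied on both sides, shows that
\begin{equation}\label{half}
|q||p|\ge c'LL^*\quad\text{on at least half of }G.
\end{equation}

We call (a) and (b) the \emph{H\"older case}. There $|Tq|\le K|q|^\theta$ and $|T^{-1}p|\le K^*|p|^{\theta^*}$, where we may assume $\theta,\theta^*<1$. Define
\[
R^*=(Kh^{\theta})^{\frac1{1+\theta}},\qquad R=(K^*h^{\theta^*})^{\frac1{1+\theta^*}},\qquad \sigma(h)=\frac{R^2R^{*2}}h,\qquad \sigma_0=\lim_{h\to0}\sigma(h).
\]
In case (a), $\sigma\equiv\sigma_0=(KK^*)^{3/2}\le C\epsilon_0^{3/2}$. In case (b), $\sigma$ is a multiple of a positive power of $h$. In case (c) we put $\sigma\equiv0$.

\begin{proposition}\label{sections}
If $\epsilon_0$ and $r_0$ are small enough, the following hold for small $h$.
\begin{enumerate}
\item[(i)] $L^2L^{*2}\le Ch$, and $L+L^*\le h^\delta$ for some $\delta>0$. In the H\"older case, $L^2L^{*2}\le C\sigma(h)h$.
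\item[(ii)] On $\Gamma$ near the origin, $b/2\le\tau\le Cb$ and $|q|^2|p|^2\le Cb$.
\item[(iii)] Let $0<\kappa<1$, and let $\sigma(h)$ be small in terms of $\kappa$. If $q+\kappa E_h\subset S_h$, then $(q'-q)\cdot Du(q)\le2h$ for every $q'\in S_h$.
\end{enumerate}
\end{proposition}

\subsection{The H\"older case}

The next lemma does not use $T^{-1}$. Put $\ell=h/R^*$, so that $K\ell^\theta=R^*$. In the lemma $R$ may be any small radius with $R\ge\ell$, and $\sigma=R^2R^{*2}/h$.

\begin{lemma}\label{trunc}
Let $m\ge1$ and $0<\kappa<1$. Let $E$ be the centered John ellipsoid of
\[
A=\conv\{q\in\overline Q:\ |q|\le mR,\ u(q)\le h\}.
\]
If $\sigma$ is small in terms of $m$ and $\kappa$, then every $q$ with $q+\kappa E\subset A$ satisfies
\[
|Tq|\le CR^*/\kappa,\qquad (q'-q)\cdot Tq\le\tfrac32h\quad(q'\in A).
\]
The constant $C$ is independent of $m$ and $\kappa$.
\end{lemma}
\begin{proof}
On $\overline Q\cap B_{\ell/2}$ we have $u\le2|q||Tq|\le h$. Hence $A$ contains a ball $B_{c\ell}(z)$ with $|z|\le\ell$. Put $\kappa'=c\kappa/n$ and $A_0=\{q:B_{\kappa'\ell}(q)\subset A\}$. This convex subset of $Q$ contains $z$ and all the points in the statement.

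Suppose $q\in A_0$ and $p=Tq$ satisfies $|p|\le2R^*/\kappa'$. Since $v(p)\le b(q,p)$, each generating point $q'$ of $A$ satisfies
\[
h\ge u(q')\ge b(q',p)-b(q,p)\ge(q'-q)\cdot p-Cm^2\kappa'^{-2}\sigma h.
\]
For small $\sigma$, it follows that $(q'-q)\cdot p\le\frac32h$ on all of $A$. Taking $q'\in B_{\kappa'\ell}(q)$ improves the assumed bound to $|p|\le3R^*/(2\kappa')$. The assumed bound holds at $z$, because $|Tz|\le R^*$. By continuity it holds throughout $A_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sections} in the H\"older case]
Apply the lemma with $\kappa=1/32$. For $q$ in the core $A'$, it gives $|p|\le C_1R^*$ and $15\,q\cdot p\le\frac32h$. Thus $v(p)\le b\le h$ if $\sigma$ is small. For $m\ge C_1$ this means $T(A')\subset A^*\cap \overline B_{C_1R^*}$. Together with the dual inclusion, conservation of mass yields
\[
|A^*|\le C|A|\le C|A^*\cap B_{C_1R^*}|.
\]
By Lemma \ref{convex}, $A^*\subset B_{C_2R^*}$, and likewise $A\subset B_{C_2R}$. Here $C_2$ is independent of $m$. Fix $m>\max\{C_1,C_2\}$, and then take $\sigma$ small enough for this $m$.

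We have shown that $u(q)>h$ when $|q|=mR(h)$, for every small $h$. Applying this at all larger small heights shows that $S_h=A$ if $r_0$ is small. This proves (i). A pair in $\Gamma$ belongs to $S_b\times S_b^*$, so $\tau-b=O(|q|^2|p|^2)=O(\sigma(b)b)$. This gives (ii). Finally, replacing $Tq$ by $Du(q)$ in Lemma \ref{trunc} costs at most $C\kappa^{-2}\sigma h$, which gives (iii).
\end{proof}

\subsection{The A3s case}

\begin{proof}[Proof of Proposition \ref{sections} in case (c)]
By \eqref{taylor} and \eqref{a3s}, on $\Gamma$ near the origin,
\[
\xi^\top b_{qq}\xi\ge c|\xi|^2|p|^2-C(\xi\cdot p)^2\ge-k(\xi\cdot Du)^2
\]
for some $k>0$. So $(e^{ku}-1)/k$ is convex on $Q\cap B_{r_0}$. Its supporting inequality proves (iii), in fact for every $q\in S_h$.

Next, $\tau-b=q\cdot D_qr-r=r_4+O\big((|q|+|p|)|q|^2|p|^2\big)$. Using \eqref{a3s} and $q\cdot p=b-r$, we obtain
\[
\tau\ge b/2+c|q|^2|p|^2
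\]
near the origin. Choose $\lambda\le1/8$ so that $T^{\pm1}$ send points of $B_{\lambda r_0}$ into $B_{r_0}$. On $\lambda S_h$, the choice $q'=8q$ gives $7\tau\le2h$. Hence $T(\lambda S_h)\subset S_h^*$, and $|q|^2|p|^2\le Ch$ on $\lambda S_h$. By symmetry $|S_h|$ and $|S_h^*|$ are comparable, and \eqref{half} gives $L^2L^{*2}\le Ch$.

By \eqref{inner},
\[
L^{*n}\ge c|S_h|\ge cL(h/L^*)^{n-1}.
\]
Inserting $L^*\le C\sqrt h/L$ gives $L\le Ch^{1/(4n)}$. This proves (i), and the remaining bounds in (ii) follow from (i) at height $b$.
\end{proof}

\subsection{Volumes and doubling}

We write $\{\tau\le h\}$ for the set of points near the origin where $\tau\le h$. By (ii), it lies in $S_{2h}$.

\begin{corollary}\label{volume}
For small $h$ we have $\tau\le h/4$ on the core $S_h'$, and $T(S_h')\subset S^*_{h/2}$. The volumes of $S_h$, $S_{h/2}$ and $S_h^*$ are comparable. Moreover,
\[
|S_h|\le Ch^{n/2},\qquad S_h\subset CE_{h/2},\qquad S_h^*\subset ChE_h^\circ.
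\]
\end{corollary}
\begin{proof}
For $q\in S_h'$, part (iii) gives $15\tau\le2h$ and $Du(q)\in64hE_h^\circ$. So $b\le h/2$, and $(q,p)\in S_{h/2}\times S^*_{h/2}$. This and its dual give the comparison of volumes.

For $\xi\in E_h$ we have $|\xi\cdot(p-Du)|\le CL^2L^{*2}\le Ch$. Thus $T(S_h')\subset ChE_h^\circ$, which implies $|S_h|\le Ch^n/|S_h|$. We also have $|S_h|\le C|S_h\cap2nE_{h/2}|$ and $|S_h^*|\le C|S_h^*\cap ChE_h^\circ|$. Lemma \ref{convex} gives the two inclusions.
\end{proof}

\section{Step 2 for the monotonicity formula: integration by parts}

Let $f(s)=(1-s)_+^2$, and define
\[
F(h)=\int_Qf(\tau/h)\,dq,\qquad \Theta(h)=h^{-n/2}F(h),\qquad e(h)=(L+L^*)^\alpha+\sigma(h).
\]
The integral is taken near the origin. By Corollary \ref{volume}, $F(h)$ is comparable to $|S_h|$, and $e(2h)\le Ce(h)$. Put $\hat p=b_{qp}p$ and
\[
N=|H^{1/2}q-H^{-1/2}\hat p|^2,\qquad \mathfrak m=(N+|q|^2|p|^2)\,dq+q^\top D_s^2u\,q.
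\]
Thus $\mathfrak m$ is a nonnegative measure.

\begin{theorem}[Monotonicity formula]\label{mono}
For a suitable $C_3$ and all $h\le h_0$, with $h_0$ small,
\[
\mathfrak d(h):=C_3e(h)-\frac{h\Theta'(h)}{\Theta(h)}\ \ge\ e(h)+c\,\frac{\mathfrak m(\{\tau\le h/2\})}{h|S_h|}.
\]
\end{theorem}
\begin{proof}
\textbf{Step 1: The curvature term.} Put
\[
W=\tau+\tau^*+q^\top b_{qq}q+2q^\top b_{qp}p+p^\top b_{pp}p.
\]
The polynomial $r_4$ is homogeneous of degree two in each variable. Up to errors $O\big((|q|+|p|)|q|^2|p|^2\big)$, Euler's identity gives
\[
\tau=\tau^*=q\cdot p+2r_4,\qquad W=4\,q\cdot p+16r_4=4\tau+8r_4.
\]
Consider the set where $\min\{\tau,\tau^*\}\le h$. In the H\"older case $|q|^2|p|^2\le C\sigma h$ there. In case (c) we use \eqref{a3s}, together with $|q\cdot p|\le Ch$ and $h\le CLL^*\le Ce$. In both cases
\begin{equation}\label{W}
|\tau^*-\tau|\le Ceh,\qquad W\ge4\tau+c|q|^2|p|^2-Ceh.
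\end{equation}
Each of the five terms in $W$ is $O(h)$ on this set.

\textbf{Step 2: The two divergence inequalities.} The gradient $Du$ is continuous and of bounded variation up to the boundary. We may therefore apply the chain rule and the Gauss--Green formula for $BV$ functions \cite[Chapter 3]{AFP} to $f(\tau/h)q$. The boundary term is nonnegative because $Q$ is convex and $0\in\overline Q$. With $\omega=2(1-\tau/h)_+$, we obtain
\[
nhF\ge\int\omega\,(\tau+q^\top b_{qq}q+q^\top Hq)\,dq+\int\omega\;q^\top D_s^2u\,q.
\]

Write the same inequality on $P$, drop its singular part, and change variables by $T$. The Jacobian is $1+O(e)$. By \eqref{W}, the resulting weight differs from $\omega$ by $O(e)$. With $\omega_-=(\omega-Ce)_+$, this gives
\[
nhF+CehF\ge\int\omega\,(\tau^*+p^\top b_{pp}p)\,dq+\int\omega_-\,p^\top H^*p\,dq.
\]

\textbf{Step 3: Completing the square.} By \eqref{ma},
\[
q^\top Hq+p^\top H^*p=2q^\top b_{qp}p+N.
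\]
Add the two inequalities, using the weight $\omega_-$ for $q^\top Hq\ge0$. This yields
\[
2nhF+CehF\ge\int\omega W\,dq+\int\omega_-\,(N\,dq+q^\top D_s^2u\,q).
\]
We have $\int\omega\tau\,dq=h^2F'$, and $\omega_-\ge\frac12$ on $\{\tau\le h/2\}$ when $e$ is small. By \eqref{W},
\[
2nhF+CehF\ge4h^2F'+c\,\mathfrak m(\{\tau\le h/2\}).
\]
Division by $4hF$ proves the theorem.
\end{proof}

Corollary \ref{volume} gives $\Theta\le C$, and \eqref{inner} gives $\Theta(h_0)\ge1/C_T$. The difference $e-\sigma_0$ decays like a power of $h$. Consequently
\begin{equation}\label{budget}
\int_h^{h_0}\mathfrak d(s)\frac{ds}s\le C_T+C\sigma_0\log\frac{h_0}h.
\end{equation}
If $\sigma_0=0$, the inequality $\mathfrak d\ge0$ also gives $|S_h|\ge h^{n/2}/C_T$. In case (a) this lower bound is not yet available, so the next subsection avoids it.

\section{Blow-up analysis}

To \emph{rescale by $(h,M)$} means to substitute $q=M\tilde q$, $p=hM^{-\top}\tilde p$ and divide $u,v,b$ by $h$. A \emph{blow-up sequence} consists of base pairs and heights $h_j$ with $h_j/h_0\to0$ and
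\[
\int_{h_j/t}^{th_j}\mathfrak d(s)\frac{ds}s\longrightarrow0\qquad\text{for every }t>1.
\]
The transport problem and $h_0$ may vary with $j$, provided the constants $c,C$ above do not. We rescale by $(h_j,M_j)$, where $M_jB_1=E_{h_j}$, and write $S_t^j=M_j^{-1}S_{th_j}$.

\subsection{Homogeneity of the limit}

\begin{proposition}\label{homog}
Along a subsequence of any blow-up sequence, there is a convex body $S$ with nonempty interior such that $S_t^j\to\sqrt t\,S$ in Hausdorff distance for every rational $t>0$.
\end{proposition}
\begin{proof}
\textbf{Step 1: The limit cost.} By Theorem \ref{mono} and doubling, for every $t>0$,
\begin{equation}\label{vanish}
e(th_j)\to0,\qquad \mathfrak m(\{\tau\le th_j\})=o(h_j|S_{h_j}|),\qquad \Theta(th_j)/\Theta(h_j)\to1.
\end{equation}
Applying \eqref{half} to the core of $S_{h_j}$ gives $L^2L^{*2}=o(h_j)$. Also $\|M_j\|\le L$, and $h_j\|M_j^{-1}\|\le CL^*$ by \eqref{inner}. By \eqref{taylor}, the rescaled functions $b$ converge to $q\cdot p$ in $C^2_{\rm loc}$.

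\textbf{Step 2: The limit potential.} By Corollary \ref{volume}, for fixed $t$ the bodies $S_t^j$ are bounded and have volume bounded below. Pass to a subsequence with $S_t^j\to S_t^\infty$ for rational $t$, and put $O=\bigcup_t\interior S_t^\infty$.

On a compact subset of $\interior S_t^\infty$, Proposition \ref{sections}(iii) applies for large $j$ and bounds the rescaled gradients $Du_j$. Before rescaling we then have $|p|\le2|Du|\le CL^*$. After rescaling, therefore, $p-Du_j=O(L^2L^{*2}/h_j)\to0$ and $D^2u_j\ge-o(1)I$.

For these $p$, every generating point $q'$ of $S_t^j$ satisfies $q'\cdot p-v_j(p)\le t+o(1)$. This passes to the convex hull. Taking $q'=q$ gives $0\le u_j(q)\le t+o(1)$.

Along a further subsequence, $u_j$ converges locally uniformly in $O$ to a convex function $u_\infty\ge0$, and $Du_j\to Du_\infty$ almost everywhere. We have $u_\infty\le t$ on $\interior S_t^\infty$, and $\{u_\infty<t\}\subset S_t^\infty$. Since $0\in S_t^\infty$ for every $t$, convexity gives
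\begin{equation}\label{level}
\lim_{s\to0}u_\infty(sq)=0\quad(q\in O),\qquad S_t^\infty=\overline{\{u_\infty<t\}}.
\end{equation}

\textbf{Step 3: The radial equation.} By \eqref{vanish}, $N\,dq$ and $q^\top D_s^2u_j\,q$ tend to zero locally in $O$. Moreover,
\[
|q^\top Hq-q\cdot\hat p|^2\le N\,q^\top Hq,\qquad q^\top Hq\le N+2q\cdot\hat p.
\]
Hence $q^\top Hq-q\cdot\hat p\to0$ in $L^1_{\rm loc}(O)$. In the limit, $q^\top D^2u_\infty q=q\cdot Du_\infty$ as distributions. Equivalently, $q\cdot Du_\infty-2u_\infty$ is constant along almost every ray. On such a ray $u_\infty(sq)=as^2+a'$, and $a'=0$ by \eqref{level}. Thus $u_\infty$ is homogeneous of degree two, and $\tau_j\to2u_\infty$ almost everywhere.

\textbf{Step 4: The domain is a cone.} Extend $u_\infty$ homogeneously to the cone $\mathcal C$ generated by $O$. Since $\{\tau_j\le t\}\subset S^j_{2t}$, dominated convergence and \eqref{vanish} show that
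\[
t^{-n/2}\int_Of(2u_\infty/t)\,dq=\int_{O/\sqrt t}f(2u_\infty)\,dq
\]
is independent of $t$. As $t\downarrow0$, the convex open sets $O/\sqrt t$ increase to $\mathcal C$. Each of them must therefore contain $\mathcal C\cap\{u_\infty<1/2\}$. It follows that $O=\mathcal C$, and \eqref{level} proves the proposition.
\end{proof}

\subsection{Application of homogeneity}

\begin{proposition}\label{almost}
If $\epsilon_0$ is small enough, then for every $\varepsilon>0$,
\[
B_{h^{1/2+\varepsilon}}\subset E_h\subset B_{h^{1/2-\varepsilon}}
\]
for small $h$, and $T^{\pm1}$ are $C^{0,1-\varepsilon}$ near $x_0$ and $y_0$.
\end{proposition}
\begin{proof}
Put $\Delta_h=S_h-S_h$, so that $2E_h\subset\Delta_h\subset2nE_h$. Call $h$ \emph{good} if
\[
2^{-1/2-\varepsilon/2}\Delta_h\subset\Delta_{h/2}\subset2^{-1/2+\varepsilon/2}\Delta_h.
\]
Proposition \ref{homog} and an argument by contradiction give $t_\varepsilon>1$ and $\eta_\varepsilon>0$ such that $h$ is good whenever
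\[
t_\varepsilon h\le h_0,\qquad \int_{h/t_\varepsilon}^{t_\varepsilon h}\mathfrak d\,\frac{ds}s\le\eta_\varepsilon.
\]
In the H\"older case these two numbers are independent of $K$, $K^*$ and $h_0$.

By \eqref{budget}, at most $C_\varepsilon(C_T+\sigma_0k)$ of the heights $2^{-i}h_0$, $i\le k$, are not good. At every height $c\Delta_h\subset\Delta_{h/2}\subset\Delta_h$, by Corollary \ref{volume}. Iteration proves the bounds for $E_h$, provided $\sigma_0$ is small in terms of $\varepsilon$. The dual bound gives, on $\Gamma$,
\[
|p|\le Cb^{1/2-\varepsilon}\le C(|q||p|)^{1/2-\varepsilon}.
\]
As the base pair is arbitrary, $T$ is H\"older with exponent $(1-2\varepsilon)/(1+2\varepsilon)$. The same holds for $T^{-1}$.

In cases (b) and (c) we have $\sigma_0=0$, so every $\varepsilon$ is allowed. In case (a), choose $\epsilon_0$ so that $\varepsilon=1/6$ is allowed. Then $T^{\pm1}\in C^{0,1/2}$, which is an instance of case (b).
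\end{proof}

Smoothness of the boundaries has not been used so far. From now on we may assume $\sigma_0=0$, and all constants may depend on $T$. In particular, $|S_h|$ is comparable to $h^{n/2}$.

\subsection{Obliqueness and quadratic limits}

By invariance of domain, $T$ pairs boundary points with boundary points.

\begin{proposition}\label{flat}
Consider boundary base pairs, or all base pairs if $x_0$ is interior. Given $\epsilon,h_2>0$, there is $h_1>0$ such that each of these pairs admits a height $h\in[h_1,h_2]$ and a matrix $M$ with
\[
|\det M|=h^{n/2},\qquad cE_h\subset MB_1\subset CE_h,
\]
and with the following property. After rescaling by $(h,M)$, we have $|u-\Pi|\le\epsilon$ on $Q\cap B_1$, where $\Pi$ is a quadratic form with $0<D^2\Pi\le CI$ and $\det D^2\Pi=1$. At a boundary pair, both inner normals are $e_n$ and $\Pi$ is even in $q_n$. The constants $c,C$ do not depend on $\epsilon$ or $h_2$.
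\end{proposition}
\begin{proof}
The integral in \eqref{budget} is now bounded. It therefore suffices to obtain the conclusion along a subsequence of any blow-up sequence. We treat boundary pairs. The interior case is the same, with half-spaces replaced by $\R^n$.

Since $\Theta^*/\Theta=1+O(e)$, the sequence is also a blow-up sequence for the dual problem. The rescaled bodies $S_1^{*j}$ are bounded and have volume bounded below. So Proposition \ref{homog} applies to them in the present normalization as well. For each fixed $t$, on the part of the rescaled graph where $b\le t$, we obtain
\begin{equation}\label{proper}
|q|^2+|p|^2\le Cb+o(1),\qquad b=q\cdot p+o(1),
\end{equation}
with $C$ independent of $t$. It follows that $b\le C\min\{|q|^2,|p|^2\}+o(1)$ there. By continuity along segments from the origin, these estimates hold whenever either $q$ or $p$ stays in a bounded set. In particular, the $u_j$ are locally uniformly Lipschitz up to the boundary.

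On bounded sets the rescaled source boundary is within $C\|M_j\|^{1+\beta}\|M_j^{-1}\|$ of its tangent plane. This tends to zero by Proposition \ref{almost}, and the target behaves in the same way. So the domains converge to half-spaces, with inner unit normals $\nu$ and $\nu^*$.

Suppose $\nu\cdot\nu^*\le\mu$ with $0<\mu<1/2$. Choose source points $q_j\to-\nu^*+\mu\nu$. Their images $p_j$ are bounded and satisfy $p_j\cdot\nu^*\ge-o(1)$. Thus $q_j\cdot p_j\le C\mu+o(1)$, and \eqref{proper} forces $\mu\ge c$. This proves $\nu\cdot\nu^*\ge c$. Multiplying $M_j$ by bounded matrices with bounded inverses, we can make both inner normals equal to $e_n$ and arrange $|\det M_j|=h_j^{n/2}$.

By \eqref{proper} and dominated convergence, $Du_\infty$ carries Lebesgue measure on $\{q_n>0\}$ to Lebesgue measure on $\{p_n>0\}$. In particular $\partial_nu_\infty\ge0$. The even extension of $u_\infty$ is therefore convex, and its gradient preserves Lebesgue measure on $\R^n$. Almost every slope is a subgradient at only one point, so the extension solves $\det D^2u_\infty=1$ in the Alexandrov sense. By the J\"orgens--Calabi--Pogorelov theorem \cite{Fi}, every entire convex solution is a quadratic polynomial. Finally, $0\le u_\infty\le C|q|^2$.
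\end{proof}

\section{$C^{2,\gamma}$ regularity of the potentials}\label{final}

\subsection{Comparison with a solution of $\det D^2w=1$}

Call a $C^1$ function $u$ an \emph{$\eta$-solution} if $D^2u\ge-\eta I$ and smooth test functions $\varphi$ satisfy the following. At an upper contact, $\det(D^2\varphi+\eta I)\ge1-\eta$. At a lower contact with $D^2\varphi>\eta I$, we have $\det(D^2\varphi-\eta I)\le1+\eta$. By Lemma \ref{visc}, a potential is an $\eta$-solution wherever $\|b_{qq}\|\le\eta$ and $|\Phi-1|\le\eta$.

\begin{lemma}\label{schauder}
Let $0<\gamma'<1$, and let $U=B_1$ or $U=B_1\cap\{q_n>\phi(q')\}$, with $\phi$ continuous. Let $u\in C^1(\overline U)$ be an $\epsilon s^{\gamma'}$-solution in $U\cap B_s$ for every $s\le1$. In the second case assume
\[
0\le\phi(q')\le\epsilon|q'|^{1+\gamma'},\qquad |\partial_nu|\le\epsilon|q|^{1+\gamma'}\ \text{ on the graph of }\phi.
\]
Suppose $|u-\Pi|\le\epsilon$ in $U$, where $\Pi$ is a quadratic polynomial with $0<D^2\Pi\le C_0I$ and $\det D^2\Pi=1$, even in $q_n$ in the second case. If $\epsilon$ is small, there is a quadratic polynomial $\Pi'$ with $\det D^2\Pi'=1$ such that
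\[
\sup_{B_1}|\Pi'-\Pi|\le C\epsilon,\qquad |u-\Pi'|\le C\epsilon|q|^{2+\gamma'}\quad\text{in }U.
\]
The constants depend only on $n,\gamma',C_0$.
\end{lemma}
\begin{proof}
We treat the second case. For the first, omit the reflection and the shift.

\textbf{Step 1: The comparison function.} Suppose that $u$ is an $\eta$-solution in $U$, that $0\le\phi\le\eta$, and that $|\partial_nu|\le\eta$ on the graph. Suppose also $|u-\Pi|\le\mu$, with $\eta\le\mu$ small. Since $u_{nn}\ge-\eta$, the boundary condition bounds $\partial_nu$ from below, and closeness to $\Pi$ bounds it from above. Thus $|\partial_nu|\le C$ in $U\cap B_{3/4}$.

Choose smooth data on $\partial B_{1/2}$, even in $q_n$ and within $\eta$ of $u(q',\max\{|q_n|,\eta\})$. By \cite{CNS}, there is a unique smooth convex solution $w$ of $\det D^2w=1$ in $B_{1/2}$ with these boundary values. It is even in $q_n$, and $|w-\Pi|\le C\mu$ by the comparison principle.

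For small $\mu$, every point of $B_{3/8}$ is the center of a section of $w$ of definite size compactly contained in $B_{1/2}$. The interior estimates of Pogorelov and Evans--Krylov \cite{Fi} then bound all derivatives of $D^2w$ there. Linear estimates for $w-\Pi$ give
\begin{equation}\label{c3}
\|w-\Pi\|_{C^3(B_{1/4})}\le C\mu.
\end{equation}

\textbf{Step 2: Barriers.} Put $Z=2\eta(2-|q|^2-q_n)$. Consider the maximum of $u-w(\cdot-\eta e_n)-Z$ over the closure of $U\cap B_{1/2}(\eta e_n)$. At an interior maximum, the matrix $D^2w-3\eta I$ would be nonnegative with determinant at least $1-\eta$. Minkowski's determinant inequality would give $1\ge(1-\eta)^{1/n}+3\eta$, which is false.

On the graph of $\phi$, evenness and convexity give $\partial_nw(\cdot-\eta e_n)\le0$. The derivative of our function in the direction $e_n$ is then at least $\eta$. The maximum is therefore attained on the sphere, where it is at most $C\eta$.

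Next consider the minimum of $u-w+Z$ over the closure of $U\cap B_{1/2}$. It is not interior, because $\det(D^2w+3\eta I)>1+\eta$. It is not on the graph inside the ball, where $\partial_nw\ge0$ and the derivative in the direction $e_n$ is at most $-\eta$. Hence it is at least $-C\eta$. We conclude that $|u-w|\le C\eta$ in $U\cap B_{1/8}$.

\textbf{Step 3: Iteration.} Let $\Pi_1$ be the second order Taylor polynomial of $w$ at $0$. It is even in $q_n$ and satisfies $\det D^2\Pi_1=1$. By \eqref{c3}, $|\Pi_1-\Pi|\le C\mu$ on $B_1$, and
\[
|u-\Pi_1|\le C(\mu\lambda^3+\eta)\quad\text{in }U\cap B_\lambda,\qquad \lambda\le1/8.
\]
Choose $\lambda$ small, and then $\mu=C_4\eta$ with $C_4$ large. The right side is then at most $\mu\lambda^{2+\gamma'}$.

Apply this successively to $\lambda^{-2k}u(\lambda^kq)$ with $\eta=\epsilon\lambda^{k\gamma'}$. The changes of the Hessians sum to $O(\epsilon)$, so the constants stay uniform. The polynomials converge to the required $\Pi'$.
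\end{proof}

\subsection{Proof of Theorem \ref{main}}

We prove the following implication. If $T\in C^{0,1-\varepsilon}$ near $x_0$, with $\varepsilon\ge0$ and
\[
\gamma':=(1+\gamma)(1-\varepsilon)-1>0,
\]
then $u\in C^{2,\gamma'}$ near $x_0$. Proposition \ref{almost} lets us apply it first with a small $\varepsilon>0$. This makes $T$ Lipschitz. A second application, with $\varepsilon=0$, gives $u\in C^{2,\gamma}$. The proof for $v$ is symmetric.

\textbf{Step 1: Expansions at the base pairs of Proposition \ref{flat}.} Rescale by $(h,M)$ as in that proposition. A point of the rescaled ball $B_s$ corresponds to a pair with $|q|+|p|\le C\varrho$, where $\varrho=(\|M\|s)^{1-\varepsilon}$. In $B_s$ the rescaled quantities $\|b_{qq}\|$ and $|\Phi-1|$ are bounded by
\[
C(h^{-1}\|M\|^2\varrho^2+\varrho^\alpha).
\]
Since boundary points are paired with boundary points, the rescaled $q_n$ and $|\partial_nu|$ are bounded on $\partial Q\cap B_s$ by
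\[
C(\|M^{-1}\|+h^{-1}\|M\|)\varrho^{1+\beta}.
\]
Proposition \ref{almost} gives $\|M\|+h\|M^{-1}\|\le C_{\varepsilon'}h^{1/2-\varepsilon'}$ for every $\varepsilon'>0$. The two bounds are therefore $o(1)s^{\gamma'}$ and $o(1)s^{1+\gamma'}$ as $h\to0$.

Take $\epsilon$ and then $h_2$ small, and apply Lemma \ref{schauder}. Since $h\ge h_1$, we can return to the original coordinates with uniform constants. Each of these base points $z$ has a quadratic polynomial $\Pi_z$ with
\begin{equation}\label{expansion}
|u(x)-\Pi_z(x)|\le C|x-z|^{2+\gamma'}
\end{equation}
on a neighborhood of uniform size. The matrix $H_z=D^2\Pi_z-b_{xx}(z,Tz)$ is bounded and uniformly positive, and it satisfies the determinant equation in \eqref{ma} at $z$.

\textbf{Step 2: Interior points near the boundary.} Let $x$ be at a small distance $d$ from $\partial\Omega$, with nearest boundary point $z$. At $x$, the function $\Pi_z-b(\cdot,Tx)$ has gradient $O(d^{1-\varepsilon})$ and Hessian $H_z+O(d^{1-\varepsilon})$.

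Normalize at $(x,Tx)$. On $B_{cd}$ the potential is within $Cd^{2+\gamma'}$ of a quadratic polynomial whose Hessian is bounded, positive, and has determinant $1+O(d^{\gamma'})$. Changing this polynomial by the same order, we make the determinant one. After rescaling $B_{cd}$ to $B_1$, Lemma \ref{schauder} applies with $\epsilon=Cd^{\gamma'}$.

We obtain \eqref{expansion} centered at $x$ in a ball of radius comparable to $d$. On that ball $|\Pi_x-\Pi_z|\le Cd^{2+\gamma'}$. Outside the ball, the expansion at $x$ follows from this bound and the expansion at $z$.

Thus \eqref{expansion} holds uniformly at all points of $\overline\Omega$ near $x_0$. Comparing the polynomials at two points on a common interior ball gives $u\in C^{2,\gamma'}$. If $x_0$ is interior, Step 2 and the boundary estimates are not needed, so $\gamma$ can be replaced by $\alpha$. \qed

\section{The one-sided criterion and closed manifolds}

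\begin{proof}[Proof of Theorem \ref{one}]
We may assume $\theta<1$. Normalize at any pair near $(x_0,Tx_0)$. In Lemma \ref{trunc} take
\[
R=h^{n/2}\ell^{1-n}=\mathrm{const}\cdot h^s,\qquad s=\frac n2-\frac{n-1}{1+\theta}.
\]
The assumption on $\theta$ is equivalent to $s+\frac\theta{1+\theta}>\frac12$. Hence $0<s<\frac12$, and $\sigma\to0$ as $h\to0$.

The lemma gives $T(A')\subset48hE^\circ$. Since $T$ transports the densities, $|T(A')|\ge c|A'|$, and so $|A|\le Ch^{n/2}$. The set $A$ contains a ball of radius $c\ell$. Its diameter is therefore at most $CR$, with $C$ independent of $m$.

Taking $m>C$ gives $u>h$ on $\{|q|=mR\}$ for all small $h$. It follows that
\[
|q|^{1/s}\le C_Tu(q)\le C_T|q||Tq|.
\]
Thus $T$ is injective near $x_0$, and its inverse is H\"older with exponent $\theta^*=s/(1-s)$. By invariance of domain, $T$ is a homeomorphism between open sets. Since $\theta^*/(1+\theta^*)=s$, the interior case of Theorem \ref{main}(b) applies.
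\end{proof}

The next argument is a quantitative form of the failure of semiconvexity of $d^2$ at the cut locus \cite{CMS}.

\begin{proof}[Proof of Theorem \ref{manifold}]
Recall that $T=\exp\nabla u$. Let $y=Tx$. The initial velocity of any minimizing geodesic $\zeta:[0,1]\to\mathcal M$ from $x$ to $y$ is a subgradient of $u$ at $x$. So $\zeta$ is unique and $\dot\zeta(0)=\nabla u(x)$.

If $y$ is a cut point, it is therefore conjugate to $x$ along $\zeta$. Take a Jacobi field $J$ with $J(0)=J(1)=0$ and $|J'(0)|=1$. Take a field $X$ along $\zeta$ with $X(0)=J'(0)$ and $X(1)=0$. Let $\mathcal E(\xi,s)$ be the energy $\frac12\int|\dot\zeta_{\xi,s}|^2$ of the curve $\zeta_{\xi,s}=\exp_\zeta(\xi J+sX)$.

The function $\mathcal E(\cdot,0)$ has a minimum at $0$ with zero second derivative, so its third derivative vanishes too. The second variation formula gives $\partial_\xi\partial_s\mathcal E(0,0)=-1$. Hence
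\[
\mathcal E(\xi,s)\le\mathcal E(0,0)-s\langle\nabla u(x),X(0)\rangle-\xi s+C(s^2+\xi^2|s|+\xi^4).
\]
Choose $\xi=\kappa s^{1/3}$ with $\kappa>0$ small. The inequality $u+v\ge-d^2/2$ gives, for small $s>0$,
\[
u(\exp_x(sX(0)))\ge u(x)+s\langle\nabla u(x),X(0)\rangle+cs^{4/3}.
\]
This contradicts either hypothesis, since $\frac{n-1}{n+1}\ge\frac13$.

The cost is thus smooth, bi-twisted and nondegenerate near each pair $(x,Tx)$. The proofs of Theorem \ref{one} and of the interior case of Theorem \ref{main} use only a neighborhood of such a pair. Under the first hypothesis, $T$ and $\exp\nabla v$ are mutually inverse and satisfy (a) locally. Under the second, Theorem \ref{one} applies. In both cases $T$ is a local $C^{1,\alpha}$ diffeomorphism. Being injective off a null set, it is a global one. Schauder theory for \eqref{ma} gives smoothness.
\end{proof}

\section{Sharpness of the exponents}

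\begin{proof}[Proof of Theorem \ref{sharp}]
\textbf{Part (i).} We use $b(x,y)=x\cdot y+\psi(x_1,y_2)$, which is bi-twisted and has $\det b_{xy}=1$. Given a smooth $\phi(s,t)$, put
\[
x=(s,-\phi_t),\qquad y=((\phi-\psi)_s,t),\qquad m_1=-\phi_{tt},\qquad m_2=(\phi-\psi)_{ss}.
\]
Then $dx=m_1\,ds\,dt$ and $dy=m_2\,ds\,dt$. If $m_1,m_2\ge0$, the functions
\[
u(x)=\sup_t\,[\phi(x_1,t)+x_2t],\qquad v(y)=\sup_s\,[sy_1-(\phi-\psi)(s,y_2)]
\]
satisfy $u+v\ge b$, with equality at these pairs $(x,y)$. Our local model is
\[
\psi_0=-\tfrac12s^2t^2,\qquad \phi_0=\tfrac1{24}(s^4-6s^2t^2-t^4),
\]
for which $m_1=m_2=\frac12(s^2+t^2)$.

To place it in a disc, take a smooth convex function $a$ that vanishes near $0$ and equals $s^2/2$ for $|s|\ge1$. Put $k(s)=a(s)-s^2/2$. Choose a cutoff $0\le\zeta\le1$ with $\zeta=1$ on $[-2,2]$ and $\|k\|_\infty\|\zeta''\|_\infty\le\frac12$. Set
\[
\phi_1=\tfrac12(s^2-t^2)+k(s)\zeta(t)-k(t)\zeta(s).
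\]
We have $(\phi_1)_{ss}=1-\zeta(t)+\zeta(t)a''(s)\ge0$ for $|s|\le1$, and $(\phi_1)_{ss}\ge\frac12$ otherwise. Likewise $(\phi_1)_{tt}\le0$. Also $\phi_1$ vanishes near the origin.

Let $\chi\in C_c^\infty(\R^2)$ equal one near the support of $\phi_1-\frac12(s^2-t^2)$. Let $\Omega=\Lambda$ be a disc containing the support of $\chi$, and take
\[
\phi=\phi_1+\epsilon\chi\phi_0,\qquad \psi=\epsilon\chi\psi_0.
\]
For small $\epsilon>0$, the functions $m_1,m_2$ are positive off the origin, and both equal $\frac\epsilon2(s^2+t^2)$ near it. So $(s,t)\mapsto x$ and $(s,t)\mapsto y$ are homeomorphisms. They are diffeomorphisms off the origin and equal the identity outside the support of $\chi$.

The resulting map $T:x\mapsto y$ is optimal for $\rho=m_2/m_1$ and $\bar\rho=1$. Here $\rho$ is smooth and positive, because it equals one near the origin. The maps $D_yb(\cdot,y)$ and $D_xb(x,\cdot)$ are $O(\epsilon)$-close to the identity in $C^2$, so the discs are mutually $c$-convex.

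Near the origin,
\[
x_2=\epsilon(\tfrac12s^2t+\tfrac16t^3),\qquad y_1=\epsilon(\tfrac16s^3+\tfrac12st^2).
\]
Hence $|t-t'|^3\le C|x-x'|$ and $|s-s'|^3\le C|y-y'|$, which gives $T^{\pm1}\in C^{0,1/3}$. On the other hand, $T(0,x_2)=(0,(6x_2/\epsilon)^{1/3})$. Taking the product with the identity map of a cube, with the bilinear cost in the new variables, gives the interior example in higher dimensions.

\textbf{Part (ii).} Write $x=(x_1,x'')\in\R\times\R^{n-1}$. On $\Omega=(-1,1)\times B_1$ take
\[
b=x\cdot y-\tfrac12x_1^2|y''|^2,\qquad U(x'')=|x''|^{\frac{2n}{n+1}},\qquad T(x)=(x_1|DU|^2,DU).
\]
The cost is bi-twisted and $\det b_{xy}=1$. For each $x$, the function $z\mapsto U(z'')-b(z,Tx)$ is convex and has a critical point at $x$. Hence $T$ is optimal onto its image.

Off the axis $\{x''=0\}$, the map $T$ is a diffeomorphism onto a bounded open set $\Lambda$ with negligible boundary. Its Jacobian $|DU|^2\det D^2U$ is radial and homogeneous of degree
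\[
2\,\frac{n-1}{n+1}-(n-1)\frac2{n+1}=0.
\]
It is therefore a positive constant, and $T$ transports one constant density to another. The map is $C^{0,\frac{n-1}{n+1}}$ and has no larger H\"older exponent at points of the axis.
\end{proof}

\end{document}
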